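\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{cnstr}[equation]{Construction}
\newtheorem{rec}[equation]{Recollection}
\newtheorem{ntn}[equation]{Notation}
\newtheorem{exm}[equation]{Example}
\newtheorem{wrn}[equation]{Warning}
\newtheorem{nul}[equation]{}
\newtheorem*{qst}{Question}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Cocone}{Cocone}
\DeclareMathOperator{\pr}{pr}
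\DeclareMathOperator*{\colim}{colim}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cH}{\check{\mathrm{H}}}
\newcommand{\Ut}{\widetilde{U}}

\title{Joins in Galois categories \& Čech cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a quasicompact separated scheme $X$. We prove that Čech cohomology computes the cohomology of every abelian étale sheaf on $X$. Artin showed this in 1971 under the hypothesis that every finite subset of $X$ has an affine neighborhood, and Schröer conjectured the general case. Along the way we prove a property of the Galois category $\Gal(X)$ of Barwick--Glasman--Haine: any two of its objects have a multicoproduct. The main new ingredient is that, on a normal integral separated scheme, an affine open and a point with henselian local ring always lie in a common quasi-affine open.

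These results extend to separated algebraic spaces and Deligne--Mumford stacks, and to nonabelian coefficients. We also prove a converse. An algebraic space of finite type over a noetherian ring is separated if and only if its Galois category has multicoproducts, and this holds if and only if its Čech and étale cohomology agree.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Fix a quasicompact separated scheme $X$. Barwick, Glasman, and Haine \cite{BGH} attach to $X$ its \emph{Galois category} $\Gal(X)$, which has the geometric points of $X$ as objects and their étale specializations as morphisms. Their Exodromy Theorem identifies constructible sheaves on $X$ with continuous representations of $\Gal(X)$, and so turns questions about the étale topology into questions about this category. Our question is whether Čech cohomology agrees with sheaf cohomology. The corresponding property of $\Gal(X)$ is a weak form of the existence of coproducts.

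\begin{cnstr}\label{cnstr:cocone}
For geometric points $x$ and $y$ of $X$, write $\Cocone(x,y)$ for the category of diagrams $x\to z\leftarrow y$ in $\Gal(X)$. This is the Galois category of the fiber product $X_{(x)}\times_X X_{(y)}$ of the two strict localizations.

Following Diers \cite{Diers}, we say that $\Gal(X)$ \emph{has multicoproducts} if, for all $x$ and $y$, each connected component of $\Cocone(x,y)$ has an initial object. We think of these initial objects as the \emph{joins} of $x$ and $y$.
\end{cnstr}

This paper has three main results: the \emph{Join}, \emph{Čech Comparison}, and \emph{Separation Theorems}.

\begin{thm}[Join; Theorems \ref{thm:multi} \& \ref{thm:acyclic}]\label{lede:join}
Let $X$ be a quasicompact separated scheme. Then $\Gal(X)$ has multicoproducts. Moreover, for any geometric points $x_1,\dots,x_n$, every connected component of
\[
X_{(x_1)}\times_X\cdots\times_X X_{(x_n)}
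\]
is a strict localization of $X$.
\end{thm}

Thus the terms of the Čech nerve of a sufficiently fine proétale covering have no higher cohomology. This proves a conjecture of Schröer \cite[Introduction]{SchroerA}.

\begin{thm}[Čech Comparison; Theorem \ref{thm:cech}]\label{lede:cech}
Let $X$ be a quasicompact separated scheme. For every abelian étale sheaf $F$ on $X$ and every $n\geq0$, the natural map
\[
\cH^n(X,F)\to\HH^n(X,F)
\]
is an isomorphism.
\end{thm}

\noindent We prove both theorems for all quasicompact Deligne--Mumford stacks with finite diagonal, and in particular for separated algebraic spaces. For the spaces one meets in algebraic geometry, the separation hypothesis is exactly what is needed.

\begin{thm}[Separation; Theorem \ref{thm:separation}]\label{lede:separation}
Let $X$ be a quasiseparated algebraic space of finite type over a noetherian ring. Then $X$ is separated if and only if $\Gal(X)$ has multicoproducts, if and only if Čech cohomology agrees with sheaf cohomology for all abelian étale sheaves on $X$.
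\end{thm}

\subsection{Čech cohomology for AF schemes}

A scheme is called \emph{AF} if each of its finite subsets lies in an affine open. Artin \cite[\S4]{Artin} proved Theorem \ref{lede:cech} for noetherian AF schemes, and this is the form in which the comparison has been used since. He reduces to the case of an affine scheme, where he shows that the ring generated by two strict henselizations is again strictly henselian. That statement descends from F.~K. Schmidt's theorem that a field with two independent henselian valuations is separably closed \cite{Schmidt}. Hübner and Schmidt have proved analogues of Artin's results for the tame topology \cite{HS}.

The AF hypothesis is a real restriction. For normal varieties it is equivalent to quasiprojectivity \cite{Benoist}, so it excludes Hironaka's smooth proper threefold, for example. It also excludes every algebraic space that is not a scheme.

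\subsection{Čech cohomology for separated schemes}

Schröer undertook to remove the hypothesis in \cite{SchroerA}. He observed that Artin uses it twice: once to show that the components of $X_{(x)}\times_XX_{(y)}$ are local, and once to show that their residue fields are separably closed. He overcame the first difficulty using modifications and contractions, first over a field \cite{SchroerA} and then in general \cite{SchroerB}. This gave the comparison theorem for the \emph{Nisnevich} topology on quasicompact separated schemes. The second difficulty remained, and he stated the étale case as a conjecture.

Schröer also suggested that an affine diagonal might be enough. Theorem \ref{lede:separation} shows that it is not enough in the étale topology, and Example \ref{exm:plane} shows that it is not enough in the Nisnevich topology either.

\subsection{Čech cohomology \& Galois categories}

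The two difficulties can be restated in terms of the Galois category. By \cite[\S12.4]{BGH}, the overcategory $\Gal(X)_{/z}$ is a poset, namely the specialization poset of the \emph{strict normalization} $X^{(z)}$. The existence of multicoproducts therefore comes down to two conditions.
\begin{itemize}
\item[(J)] Any two elements of a poset $\Gal(X)_{/z}$ have a least upper bound.
\item[(I)] A minimal cocone $x\to w\leftarrow y$ has no nontrivial automorphisms.
\end{itemize}
For separated schemes, (J) is Schröer's theorem \cite[Theorem 2.1]{SchroerB}. Condition (I) says that two inertia groups intersect trivially, and it is what was missing.

Each condition concerns two points with henselian local rings on a normal separated scheme. For (J) this scheme is a strict normalization, and for (I) it is the quotient of one by the automorphism group of the cocone. We prove (J) and (I) together by showing that such points always have a common affine neighborhood.

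\begin{thm}[Affine Neighborhoods; Theorem \ref{thm:affine}]\label{lede:affine}
Let $T$ be a normal integral separated scheme, $V\subset T$ an affine open, and $x\in T$ a point whose local ring is henselian. Then $V\cup\{x\}$ is contained in a quasi-affine open of $T$.
\end{thm}

\noindent The nearest earlier result that we know is due to Mathur and Schröer \cite[\S2]{MS}, who enlarge affine neighborhoods of finite sets so as to include points of codimension at most one.

\subsection{Other consequences}

By Theorem \ref{lede:affine}, the absolute integral closure of an integral separated scheme is AF. A compactness argument brings part of this down to a finite level: for each $n$, every quasicompact separated scheme has a finite cover in which any $n$ points lie in an affine open (Theorem \ref{thm:chow}).

The Join Theorem also gives a comparison theorem for presheaves of spaces (Theorem \ref{thm:nonabelian}). In particular, the étale homotopy type of a separated noetherian scheme can be computed from Čech nerves, with no need for hypercoverings (Corollary \ref{cor:shape}). For quasiprojective schemes this is due to Friedlander \cite[\S8]{Friedlander}.

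\subsection{Technical overview}

The Join Theorem is proved in three steps.
\begin{enumerate}
\item We prove Theorem \ref{lede:affine} in \S\ref{sec:henselian}. Hensel's Lemma at $x$ lets us approximate certain functions near $x$ by roots of polynomials that are monic over $V$. Since $V$ is normal, these roots are regular on $V$. Separatedness then lets us assemble them into a function that separates the two boundaries.
\item We deduce (J) and (I), and hence the existence of multicoproducts, in \S\ref{subsec:multi}.
\item Exodromy shows that a scheme whose Galois category has an initial object is acyclic. This proves the rest of the Join Theorem when $X$ is normal, and a dévissage gives the general case (\S\ref{subsec:devissage}).
\end{enumerate}
The passage from the Join Theorem to Čech cohomology in \S\ref{sec:cech} follows Artin. The Separation Theorem is proved in \S\ref{sec:separation}.

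\subsection{Open problems}

Theorem \ref{lede:separation} needs some finiteness hypothesis (Warning \ref{wrn:finiteness}).

\begin{qst}
For an arbitrary quasicompact quasiseparated scheme $X$, is the agreement of Čech and étale cohomology equivalent to the existence of multicoproducts in $\Gal(X)$?
\end{qst}

\begin{qst}
Our proof of Theorem \ref{thm:chow} is not effective. For a fixed variety, how fast must the degree of the cover grow with $n$?
\end{qst}

\subsection{Terminology \& notations}

\begin{nul}
A scheme is \emph{coherent} if it is quasicompact and quasiseparated. It is \emph{local} if it is the spectrum of a local ring, and \emph{strictly local} if that ring is strictly henselian. If $f$ is a function on a scheme $U$, then $U_f$ is the locus where $f$ is invertible. If $A$ and $A'$ are subrings of a field, then $A\cdot A'$ is the subring they generate. We use the limit arguments of \cite[IV, \S8 \& 17.7.8]{EGA} freely.
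\end{nul}

\begin{nul}
By a \emph{stack} we mean a quasicompact Deligne--Mumford stack whose diagonal is quasicompact and separated. It is \emph{separated} if its diagonal is finite. Quasicompact separated schemes and algebraic spaces are separated stacks, and the reader may take every stack below to be a scheme.

If $U$ and $V$ are affine schemes over a separated stack $X$, then $U\times_XV$ is finite over $U\times V$, hence affine. We write $U^n$ for the $n$-fold fiber product of $U$ over $X$. A \emph{proétale $X$-scheme} is a cofiltered limit, along affine morphisms, of coherent schemes étale over $X$.
\end{nul}

\begin{nul}\label{nul:rydh}
We use two theorems of Rydh \cite[Theorems B \& D]{Rydh}. Every separated stack receives a finite surjection from a scheme. Every separated stack is a cofiltered limit, along affine morphisms, of separated stacks of finite type over $\ZZ$.
\end{nul}

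\begin{nul}
Cohomology is étale cohomology unless we say otherwise. The group $\cH^n(X,F)$ is the colimit of the groups $\HH^n(F(U^{\bullet+1}))$ over the étale surjections $U\to X$ from schemes, preordered by refinement.
\end{nul}

\section{Aide-mémoire on Galois categories \& acyclic schemes}\label{sec:aide}

In \S\ref{subsec:gal} we collect what we need from \cite{BGH}, and in \S\ref{subsec:acyclic} we review acyclic schemes. In \S\ref{subsec:initial} we relate the two by means of initial objects.

\subsection{Undercategories \& overcategories}\label{subsec:gal}

\begin{rec}
Let $X$ be a stack. The objects of $\Gal(X)$ are the geometric points of $X$. A morphism $x\to y$ is a lift of $y$ to the strict localization $X_{(x)}$, or equivalently an $X$-morphism $X_{(y)}\to X_{(x)}$.

Let $P$ be a coherent scheme. The isomorphism classes of objects of $\Gal(P)$ are the points of $P$. The automorphism group of an object is the absolute Galois group of the residue field. There is a morphism $w\to z$ if and only if the image of $w$ lies in the closure of the image of $z$. The \emph{strict normalization} $P^{(z)}$ is the normalization of this closure in an algebraic closure of its function field.
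\end{rec}

The category $\Gal(P)$ carries a profinite structure, from which the étale topos of $P$ can be recovered. Our notation always refers to the underlying category. The profinite structure enters through part (2) of the next theorem.

\begin{thm}[Barwick--Glasman--Haine]\label{thm:BGH}
Let $P$ be a coherent scheme.
\begin{enumerate}
\item[\upshape(1)] For every geometric point $z$, the overcategory $\Gal(P)_{/z}$ is equivalent to the poset of points of $P^{(z)}$, where $w\leq w'$ if $w$ lies in the closure of $w'$ {\upshape\cite[\S12.4]{BGH}}.
\item[\upshape(2)] If a morphism of coherent schemes $P'\to P$ induces an equivalence of categories $\Gal(P')\to\Gal(P)$, then it induces an equivalence of étale topoi {\upshape\cite[\S\S3.11, 10.3, \& 12.1]{BGH}}.
\end{enumerate}
\end{thm}

\begin{nul}\label{nul:proetale}
Let $P$ be a proétale scheme over a stack $X$. A geometric point of $P$ is a geometric point $z$ of $X$ together with a lift to $P$, and $P_{(z)}=X_{(z)}$. In particular, a strictly local proétale $X$-scheme is a strict localization of $X$. It also follows that $\Gal(P)$ is the category of elements of the functor $z\mapsto\Hom_X(X_{(z)},P)$. Hence
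\[
\Gal(X_{(x)})\simeq\Gal(X)_{x/}\qquad\text{and}\qquad\Gal(X_{(x)}\times_XX_{(y)})\simeq\Cocone(x,y).
\]
\end{nul}

\begin{wrn}
It is stated in \cite[\S12.4]{BGH} that the posets $\Gal(X)_{/z}$ have finite nonempty joins for every coherent scheme $X$. This requires the separation hypothesis of \cite{SchroerB}, as the plane with doubled origin shows. We do not use that statement.
\end{wrn}

\subsection{Acyclic schemes}\label{subsec:acyclic}

\begin{dfn}
A coherent scheme $P$ is \emph{acyclic} if every étale surjection $W\to P$ has a section.
\end{dfn}

The following is well known; see \cite[\S3]{Artin} and \cite[\S4]{SchroerA}. We regard a connected component of $P$ as the limit of its clopen neighborhoods.

\begin{lem}\label{lem:acyclic}
\begin{enumerate}
\item[\upshape(1)] A cofiltered limit of acyclic schemes along affine morphisms is acyclic.
\item[\upshape(2)] A coherent scheme is acyclic if and only if all of its connected components are.
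\item[\upshape(3)] A connected coherent scheme is acyclic if and only if it is strictly local.
\end{enumerate}
\end{lem}

\begin{proof}
In the definition of acyclicity it suffices to consider affine $W$, which are of finite presentation over $P$. Such an étale surjection descends to some stage of a limit, and this proves (1).

Clopen subschemes of an acyclic scheme are acyclic, so by (1) its components are acyclic. Conversely, a section of $W$ over a component extends to a clopen neighborhood. Finitely many such neighborhoods cover $P$, and we can make them disjoint. This proves (2).

Strictly local schemes are acyclic. Suppose that $P$ is connected and acyclic, and let $w$ be a geometric point over a closed point $p$. Let $W$ be an affine étale neighborhood of $w$, shrunk so that its fiber over $p$ is one point. The surjection $W\sqcup(P\smallsetminus\{p\})\to P$ has a section, which lands in $W$ because $P$ is connected. So every étale neighborhood of $w$ is refined by $P$ itself, and $P=P_{(w)}$.
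\end{proof}

\subsection{Initial objects}\label{subsec:initial}

\begin{prp}\label{prp:criterion}
Let $P$ be a coherent scheme satisfying the following conditions.
\begin{itemize}
\item[\upshape(J)] Every strict normalization $P^{(z)}$ is local.
\item[\upshape(I)] Every closed point of $P$ has separably closed residue field.
\end{itemize}
Then every connected component of the category $\Gal(P)$ has an initial object.
\end{prp}

\begin{proof}
Write $C=\Gal(P)$. By (J) and Theorem \ref{thm:BGH}(1), each $C_{/z}$ has an initial object $m_z\colon w(z)\to z$. For a morphism $f\colon z\to z'$ we have $C_{/z}\simeq(C_{/z'})_{/f}$, so $fm_z$ is initial in $C_{/z'}$. Hence the isomorphism class of $w(z)$ depends only on the connected component of $z$.

Put $w=w(z)$. Taking $f=m_z$, we see that $m_zm_w$ and $m_z$ are both initial in $C_{/z}$, so $m_w$ is an isomorphism. The poset $C_{/w}$ thus has only one element. This means that $w$ lies over a closed point of $P$, and by (I) it has no nontrivial automorphisms.

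Now let $z'$ lie in the component of $z$. There is a morphism $w\simeq w(z')\to z'$. Every morphism $w\to z'$ is initial in $C_{/z'}$, because the identity is initial in $C_{/w}$. So any two such morphisms differ by an automorphism of $w$, and are equal.
\end{proof}

\begin{prp}\label{prp:initial}
Let $P$ be a coherent scheme. If $\Gal(P)$ has an initial object, then $P$ is acyclic.
\end{prp}

\begin{proof}
If $w$ is initial, then $\Gal(P_{(w)})\simeq\Gal(P)_{w/}\to\Gal(P)$ is an equivalence. By Theorem \ref{thm:BGH}(2), the global sections of any étale sheaf of sets on $P$ are given by its stalk at $w$. The sheaf of sections of an étale surjection has nonempty stalks, so it has a global section.
\end{proof}

\begin{wrn}
The components of the category $\Gal(P)$ can be smaller than the components of the scheme $P$. The ring of continuous complex functions on $[0,1]$ has connected spectrum, but its Galois category has a component for each point of $[0,1]$. This is the reason for the dévissage in \S\ref{subsec:devissage}.
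\end{wrn}

\section{Henselian points of separated schemes}\label{sec:henselian}

This section contains the commutative algebra. In \S\ref{subsec:approx} we prove an approximation lemma, and in \S\ref{subsec:affine} we use it to construct affine neighborhoods. In \S\ref{subsec:artin} we treat two henselian points of an affine scheme, and in \S\ref{subsec:chow} we give an application to finite covers.

\subsection{Approximation by integral elements}\label{subsec:approx}

Schmidt and Artin both solve an equation in one henselian ring and then examine the solution in a second ring. The next lemma does the same. Its equation is chosen so that the coefficients need not lie in both rings.

\begin{lem}\label{lem:approx}
Let $L$ be a field, $A\subset L$ a henselian local subring with maximal ideal $\mm$, and $R'\subset L$ a subring that is integrally closed in $L$. Let $a\in\mm$ and $t\in R'$ be nonzero elements such that
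\[
a\in R'[t^{-1}]\qquad\text{and}\qquad t^{-1}\in A[a^{-1}].
\]
Then for every $N\geq1$ there is an element $h\in A\cap R'$ with $h-a\in a^NA$.
\end{lem}

\begin{proof}
Choose a power $b$ of $t$ such that $ab\in R'$. Since $b^{-1}\in A[a^{-1}]$, there is an $n\geq2$ such that
\[
\varepsilon=a^{n-1}/b
\]
lies in $a^NA\subset\mm$. The polynomial $Y^n-Y^{n-1}+\varepsilon$ has $1$ as a simple root modulo $\mm$, so it has a root $w\in1+\mm$. Thus $1-w=\varepsilon/w^{n-1}$. Put $h=a/w\in A$. Then
\[
h-a=a(1-w)/w=a\varepsilon/w^n\in a^NA.
\]
Multiplying by $b$ gives $b(h-a)=a^n/w^n=h^n$. So $h$ is a root of the monic polynomial $Y^n-bY+ab$, whose coefficients lie in $R'$. Therefore $h\in R'$.
\end{proof}

\subsection{Affine neighborhoods}\label{subsec:affine}

\begin{thm}\label{thm:affine}
Let $T$ be a normal integral separated scheme, $V\subset T$ an affine open, and $x\in T$ a point whose local ring is henselian. Then $V\cup\{x\}$ is contained in a quasi-affine open of $T$.
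\end{thm}

\begin{proof}
We may assume that $V=\Spec R'$ is nonempty and does not contain $x$. Let $U=\Spec R$ be an affine neighborhood of $x$, and put $A=\OO_{T,x}$. We regard all of these rings as subrings of the function field $L$. Because $T$ is separated, $U\cap V$ is affine with coordinate ring $R\cdot R'$.

Cover $U\cap V$ by finitely many nonempty opens that are principal in both $U$ and $V$ \cite[Tag 01IW]{Stacks}, say $U_{s_i}=V_{t_i}$ with $s_i\in R$ and $t_i\in R'$. Thus $R[s_i^{-1}]=R'[t_i^{-1}]$. Since $x\notin V$, each $s_i$ lies in the maximal ideal of $A$. The products $s_it_i$ generate the unit ideal of $R\cdot R'$, and every element of this ring is a sum of products $rr'$ with $r\in R$ and $r'\in R'$. Allowing repetitions among the pairs $(s_i,t_i)$, we can therefore write
\[
1=\sum_i a_ib_i,\qquad 0\neq a_i\in s_iR,\qquad b_i\in t_iR'.
\]

We have $a_i\in R'[t_i^{-1}]$, and both $t_i^{-1}$ and $b_i$ lie in $R[s_i^{-1}]\subset A[a_i^{-1}]$. Applying Lemma \ref{lem:approx} with $N$ large, we obtain elements $h_i\in R'$ such that $(h_i-a_i)b_i\in a_iA\subset s_iA$. Put $\gamma=\sum_ih_ib_i$. Then
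\[
\gamma\in\sum_it_iR'\qquad\text{and}\qquad\gamma-1=\sum_i(h_i-a_i)b_i\in\sum_is_iA.
\]
Choose a principal open $U'\subset U$ containing $x$ such that $\gamma-1\in\sum_is_i\OO(U')$, and let $W=V\cup U'$. Then $\gamma$ is a regular function on $W$.

The first relation gives $V_\gamma\subset\bigcup_iV_{t_i}\subset U$. Hence $W_\gamma=V_\gamma\cup U'_\gamma$ is a quasicompact open of $U$, and is quasi-affine. The second relation gives $U'_{1-\gamma}\subset\bigcup_iU_{s_i}\subset V$. Hence $W_{1-\gamma}=V_{1-\gamma}$ is affine. It follows that the morphism $\gamma\colon W\to\Aff^1_{\ZZ}$ is quasi-affine, since this can be checked locally on the target. So $W$ is quasi-affine.
\end{proof}

\begin{cor}\label{cor:affine}
Let $T$ be a normal integral separated scheme. Any finite set of points of $T$ with henselian local rings is contained in an affine open.
\end{cor}

\begin{proof}
A finite subset of a quasi-affine scheme lies in an affine open \cite[Tag 01ZY]{Stacks}. Now use Theorem \ref{thm:affine} and induct on the number of points.
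\end{proof}

\subsection{Two henselian points of an affine scheme}\label{subsec:artin}

The next result is due to Artin \cite[\S\S1--2]{Artin}. We include a short proof of the form that we need.

\begin{prp}\label{prp:artin}
Let $D$ be a normal domain with fraction field $L$, and let $\pp$ and $\qq$ be primes such that $A=D_\pp$ and $A'=D_\qq$ are strictly henselian. Put $B=A\cdot A'$.
\begin{enumerate}
\item[\upshape(1)] The ring $B$ is normal and local.
\item[\upshape(2)] If $B=L$, then $L$ is separably closed.
\end{enumerate}
\end{prp}

\begin{proof}
The ring $B$ is a localization of $D$, so it is normal. If one of the two primes contains the other, then $B$ is $A$ or $A'$, and both claims are clear. Assume otherwise, and write $\mm$ and $\mm'$ for the maximal ideals of $A$ and $A'$. We first show the following.
\begin{itemize}
\item[($\ast$)] For every finite subset $\Sigma\subset B$ containing $1$, there is an element $g$ with $g\Sigma\subset\mm$ and $(1-g)\Sigma\subset\mm'$.
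\end{itemize}
Choose $s\in D\smallsetminus\pp$ and $s'\in D\smallsetminus\qq$ with $ss'\Sigma\subset D$. After multiplying them by elements of $\qq\smallsetminus\pp$ and $\pp\smallsetminus\qq$ respectively, we may assume that $s\in\qq$ and $s'\in\pp$. Then $s^2+s'^2$ is a unit in both $A$ and $A'$, and $g=s'^2/(s^2+s'^2)$ has the required property. Note that $g$ is a unit of $A'$ and $1-g$ is a unit of $A$. Both are therefore units of $B$.

(1) Let $e\in B$. We show that $e$ or $e-1$ is a unit. Choose $g$ for $\Sigma=\{1,e\}$, so that $c=eg(1-g)$ lies in $\mm\cap\mm'$. By Hensel's Lemma there is a $w\in\mm$ with $w(1-w)=c$. As $A'$ is normal, $w\in A'$.

If $w$ is a unit of $A'$, then $c=w(1-w)$ is a unit of $B$, and so is $e$. If $w\in\mm'$, then $w-g$ is a unit of $A'$ and $1-w-g$ is a unit of $A$. Their product is
\[
w(1-w)-g(1-g)=(e-1)g(1-g),
\]
so $e-1$ is a unit of $B$.

(2) Let $L_1/L$ be a finite Galois extension, and let $A_1$ be the integral closure of $A$ in $L_1$. This is a henselian local ring, with maximal ideal $\mm_1$, say. Choose a primitive element $\theta\in A_1$. Let $f\in A[Y]$ be its minimal polynomial and $\delta\neq0$ the discriminant of $f$. Since the residue field of $A'$ is infinite, there is a monic $f_0\in A'[Y]$ of the same degree whose reduction is a product of distinct linear factors.

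Apply ($\ast$) to a set containing the coefficients of $f-f_0$ and of $\delta^{-2}(f-f_0)$. The monic polynomial $h=(1-g)f+gf_0$ then satisfies
\[
h-f\in\delta^2\mm[Y]\qquad\text{and}\qquad h-f_0\in\mm'[Y].
\]
By the second relation, $h$ splits into linear factors over $A'$. By the first relation, and because $f'(\theta)$ divides $\delta$ in $A_1$, the polynomial
\[
h(\theta+\delta Y)/(\delta f'(\theta))
\]
has coefficients in $A_1$, constant term in $\mm_1$, and linear coefficient in $1+\mm_1$. It therefore has a root $u\in\mm_1$ \cite[Tag 04GG]{Stacks}. So $\theta+\delta u$ is a root of $h$, and it lies in $L$.

It follows that $\sigma\theta-\theta\in\delta\mm_1$ for every automorphism $\sigma$ of $L_1/L$. If $\sigma\neq1$, then $\sigma\theta-\theta$ divides $\delta$ in $A_1$, and we get $\delta\in\delta\mm_1$. This is impossible, so $L_1=L$.
\end{proof}

\subsection{Finite covers with many affine opens}\label{subsec:chow}

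The result of this subsection is not used in the rest of the paper.

\begin{thm}\label{thm:chow}
Let $X$ be a separated stack and $n\geq1$. There is a finite surjection $X'\to X$ from a scheme in which any $n$ points lie in a common affine open.
\end{thm}

\begin{proof}
The conclusion passes from $X$ to any stack that is affine over $X$. By \ref{nul:rydh} we may thus assume that $X$ is a separated scheme of finite type over $\ZZ$. Treating the irreducible components separately, we may assume that $X$ is integral.

Let $X^+$ be the normalization of $X$ in an algebraic closure of its function field. It is the cofiltered limit of the normalizations $X_\lambda$ in finite subextensions, which are finite over $X$. Every monic polynomial over a local ring of $X^+$ splits, so these rings are henselian. By Corollary \ref{cor:affine}, the set of $n$-tuples of points of $X^+$ is covered by the sets $\Omega\times\cdots\times\Omega$, where $\Omega$ runs through the affine opens of $X^+$. These sets are open for the product of the constructible topologies, which is compact. So finitely many $\Omega$ suffice. For large $\lambda$ they are preimages of affine opens of $X_\lambda$. Since $X^+\to X_\lambda$ is surjective, we can take $X'=X_\lambda$.
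\end{proof}

\begin{nul}
One cannot choose $X'$ independently of $n$, because the AF property descends along finite surjections of separated excellent schemes \cite[Corollary 48]{Kollar}. On the other hand, Włodarczyk showed that a normal variety over an algebraically closed field is a closed subvariety of a toric variety as soon as any two of its points lie in an affine open \cite{Wlodarczyk}. Taking $n=2$, we see that every variety over such a field has a finite cover by a closed subvariety of a toric variety.
\end{nul}

\section{Joins}\label{sec:joins}

We now prove the Join Theorem. In \S\ref{subsec:multi} we verify the conditions of Proposition \ref{prp:criterion}, and in \S\ref{subsec:devissage} we pass from the Galois category back to the scheme.

\subsection{Multicoproducts}\label{subsec:multi}

\begin{ntn}
Given a homomorphism from a ring $S$ to a field $L$, we write $S^L$ for the integral closure in $L$ of the image of $S$.
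\end{ntn}

\begin{lem}\label{lem:ZMT}
Let $S\to S'$ be an étale ring map and $S'\to L$ a homomorphism to a field. Then $\Spec S'^L\to\Spec S^L$ is an open immersion.
\end{lem}

\begin{proof}
By Zariski's Main Theorem \cite[Tag 00QB]{Stacks}, there are a finite $S$-subalgebra $S''\subset S'$ and elements $f_j\in S''$ that generate the unit ideal of $S'$ and satisfy $S''[f_j^{-1}]=S'[f_j^{-1}]$. We have $S''^L=S^L$, and integral closure commutes with localization. So the map $S^L\to S'^L$ becomes an isomorphism after inverting any $f_j$, and the $f_j$ generate the unit ideal of $S'^L$.
\end{proof}

\begin{prp}\label{prp:core}
Let $x$ and $y$ be geometric points of a separated stack $X$, and let $P=X_{(x)}\times_XX_{(y)}$. Let $L$ be an algebraic extension of the residue field of a point of $P$. Then there are a normal domain $D$ with fraction field $L$ and primes $\pp,\qq\subset D$ such that $D_\pp$ and $D_\qq$ are strictly henselian and
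\[
\OO(P)^L=D_\pp\cdot D_\qq.
\]
\end{prp}

\begin{proof}
Choose affine étale neighborhoods $U$ of $x$ and $V$ of $y$, and put
\[
R=\OO(U)^L,\qquad R'=\OO(V)^L,\qquad C=\OO(U\times_XV)^L.
\]
Since $P$ is proétale over $U$ and over $V$, the field $L$ is algebraic over the images of $\OO(U)$ and $\OO(V)$. So $R$, $R'$, and $C$ are normal domains with fraction field $L$. By Lemma \ref{lem:ZMT}, $\Spec C$ is an open subscheme of both $\Spec R$ and $\Spec R'$. Glue these two schemes along $\Spec C$ to obtain a normal integral scheme $T$.

The morphism $\Spec C\to\Spec R\times\Spec R'$ is an immersion, because its first component is one. It is integral, because $U\times_XV$ is finite over $U\times V$. It is therefore a closed immersion, and $T$ is separated.

Put $A=\OO(X_{(x)})^L$. This is a domain that is integral over a strictly henselian local ring, so it is itself strictly henselian and local. We claim that $A$ is a local ring of $T$. Let $\xi\in\Spec R$ be the image of the closed point of $\Spec A$. Clearly $\OO_{T,\xi}\subset A$. The ring $A$ is the union of the rings $\OO(U')^L$, where $U'$ runs through the affine étale neighborhoods of $x$ over $U$. By Lemma \ref{lem:ZMT}, $\Spec\OO(U')^L$ is an open subscheme of $\Spec R$. It contains $\xi$, since $\Spec A$ maps to it. Hence $\OO(U')^L\subset\OO_{T,\xi}$, which proves the claim. In the same way, $A'=\OO(X_{(y)})^L$ is a strictly henselian local ring of $T$.

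By Corollary \ref{cor:affine}, the two points lie in an affine open $\Spec D\subset T$. Thus $A=D_\pp$ and $A'=D_\qq$ for suitable primes. The ring $A\cdot A'$ is a localization of $D$, so it is integrally closed in $L$. It is contained in $\OO(P)^L$. Finally, $P$ is finite over $X_{(x)}\times X_{(y)}$, so $\OO(P)^L$ is integral over $A\cdot A'$. The two rings are therefore equal.
\end{proof}

\begin{thm}\label{thm:multi}
Let $X$ be a separated stack. Then $\Gal(X)$ has multicoproducts.
\end{thm}

\begin{proof}
By \ref{nul:proetale}, it suffices to verify the conditions of Proposition \ref{prp:criterion} for the affine scheme $P=X_{(x)}\times_XX_{(y)}$.

For (J), let $L$ be an algebraic closure of the residue field at a geometric point $z$ of $P$. Then $P^{(z)}=\Spec\OO(P)^L$, and this is local by Propositions \ref{prp:core} and \ref{prp:artin}(1).

For (I), let $L$ be the residue field of a closed point of $P$. Then $\OO(P)^L=L$, and this field is separably closed by Propositions \ref{prp:core} and \ref{prp:artin}(2).
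\end{proof}

\subsection{From multicoproducts to acyclicity}\label{subsec:devissage}

Reductions of the following kind also appear in \cite{Artin} and \cite{SchroerA}.

\begin{prp}\label{prp:two}
Let $x$ and $y$ be geometric points of a separated stack $X$. Then $P=X_{(x)}\times_XX_{(y)}$ is acyclic.
\end{prp}

\begin{proof}
Write $X=\lim_\alpha X_\alpha$ as in \ref{nul:rydh}. Then $X_{(x)}$, $X_{(y)}$, and $P$ are the limits of the corresponding affine schemes for the $X_\alpha$. By Lemma \ref{lem:acyclic}(1) we may assume that $X$ is of finite type over $\ZZ$.

Suppose first that $X$ is normal. Then $P$ is a cofiltered limit of normal noetherian affine schemes along étale morphisms. A connected component $P_0$ of $P$ is a limit of connected components of these schemes, so it is irreducible. Hence $\Gal(P_0)$ is a connected component of the category $\Gal(P)$. It has an initial object by Theorem \ref{thm:multi}, so $P_0$ is acyclic by Proposition \ref{prp:initial}. By Lemma \ref{lem:acyclic}(2), $P$ is acyclic.

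In general we use noetherian induction. Let $X'\to X$ be the normalization of $X_{\mathrm{red}}$. It is finite and surjective, and it is a closed immersion over the complement of a nowhere dense reduced closed substack $Z\subset X$. Put $P'=P\times_XX'$ and $P_Z=P\times_XZ$. The scheme $X_{(x)}\times_XX'$ is a finite disjoint union of strict localizations of $X'$, and similarly for $y$. So $P'$ is acyclic by the normal case. Likewise, $P_Z$ is acyclic by the inductive hypothesis.

Let $W\to P$ be an étale surjection, and choose a section of $W_Z=W\times_XZ\to P_Z$. The section is an open immersion. Remove from $W$ the complement of its image in $W_Z$, which is a closed subset. Then $W\to P$ is still surjective, and $W_Z\to P_Z$ is now an isomorphism.

Choose a $P$-morphism $s\colon P'\to W$. Two geometric points of $P'$ with the same image in $P$ have the same image under $s$. Indeed, over $Z$ the geometric fibers of $W\to P$ are single points, and away from $Z$ the morphism $P'\to P$ is a monomorphism. As the diagonal of $W\to P$ is open, the two pullbacks of $s$ to $P'\times_PP'$ agree. Sections of étale morphisms descend along finite surjections \cite[Exposé IX, \S3]{SGA1}, so $s$ descends to a section of $W\to P$.
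\end{proof}

\begin{thm}\label{thm:acyclic}
Let $X$ be a separated stack, and let $U_1,\dots,U_n$ be acyclic affine proétale $X$-schemes. Then $U_1\times_X\cdots\times_XU_n$ is acyclic, and each of its connected components is a strict localization of $X$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:acyclic} and \ref{nul:proetale}, a proétale $X$-scheme is acyclic if and only if its components are strict localizations of $X$. By induction we may assume that $n=2$. A component of $U_1\times_XU_2$ maps into a component $X_{(x)}$ of $U_1$ and a component $X_{(y)}$ of $U_2$. It is then a component of $X_{(x)}\times_XX_{(y)}$, and Proposition \ref{prp:two} applies.
\end{proof}

\section{Čech cohomology \& Čech homotopy types}\label{sec:cech}

Throughout this section $X$ is a separated stack. In \S\ref{subsec:refine} we show that coverings of the terms of a Čech nerve are refined by Čech nerves. We deduce the comparison theorem for abelian sheaves in \S\ref{subsec:abelian}, and for presheaves of spaces in \S\ref{subsec:nonabelian}.

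\subsection{Refining coverings of fiber products}\label{subsec:refine}

\begin{cnstr}\label{cnstr:cover}
Let $U\to X$ be an étale surjection with $U$ affine. Every ring has a faithfully flat ind-étale algebra over which every faithfully flat étale algebra has a retraction \cite[\S2.2]{BS}. So there is a cofiltered system of affine étale surjections $U_\lambda\to U$ whose limit $\Ut$ is acyclic. We fix such a system.

Any étale surjection onto $X$ acquires a section over $\Ut$, and hence over some $U_\lambda$. Thus the $U_\lambda$ are cofinal among the étale coverings of $X$.
\end{cnstr}

The following extends \cite[Theorem 4.1]{Artin}.

\begin{thm}\label{thm:refine}
For every $\lambda$, every $n\geq1$, and every étale surjection $W\to U_\lambda^n$, there is a $\mu\geq\lambda$ such that $U_\mu^n\to U_\lambda^n$ factors through $W$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:acyclic}, the scheme $\Ut^n=\lim_\mu U_\mu^n$ is acyclic, so $\Ut^n\to U_\lambda^n$ lifts to $W$. Since $W$ is locally of finite presentation over $U_\lambda^n$, the lift factors through some $U_\mu^n$.
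\end{proof}

\subsection{Abelian coefficients}\label{subsec:abelian}

\begin{thm}[Čech Comparison]\label{thm:cech}
Let $X$ be a separated stack and $F$ an abelian étale sheaf on $X$. Then $\cH^n(X,F)\to\HH^n(X,F)$ is an isomorphism for all $n\geq0$.
\end{thm}

\begin{proof}
The filtered colimit of the descent spectral sequences of the coverings $U_\lambda\to X$ is a spectral sequence
\[
E_1^{p,q}=\colim_\lambda\HH^q(U_\lambda^{p+1},F)\Longrightarrow\HH^{p+q}(X,F).
\]
For $q>0$, a class in $\HH^q(U_\lambda^{p+1},F)$ vanishes on some étale covering of $U_\lambda^{p+1}$. By Theorem \ref{thm:refine} it vanishes on some $U_\mu^{p+1}$. So $E_1^{p,q}=0$ for $q>0$, and the edge map $E_2^{n,0}\to\HH^n(X,F)$ is an isomorphism. Because the $U_\lambda$ are cofinal, $E_2^{n,0}=\cH^n(X,F)$, and the edge map is the comparison map.
\end{proof}

\subsection{Nonabelian coefficients}\label{subsec:nonabelian}

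\begin{thm}\label{thm:nonabelian}
Let $F$ be a presheaf of $r$-truncated spaces on the category of affine étale $X$-schemes that carries finite disjoint unions to products. Let $F^\sharp$ be its étale sheafification. Then the natural map
\[
\colim_\lambda\ \lim_{[m]\in\Delta}F(U_\lambda^{m+1})\to F^\sharp(X)
\]
is an equivalence.
\end{thm}

\begin{proof}
Extend $F$ and $F^\sharp$ to cofiltered limits $Q=\lim_\alpha Q_\alpha$ of affine étale $X$-schemes by setting $F(Q)=\colim_\alpha F(Q_\alpha)$, and likewise for $F^\sharp$. For each $\lambda$ we have $F^\sharp(X)\simeq\lim_\Delta F^\sharp(U_\lambda^{\bullet+1})$, and totalizations of $r$-truncated spaces commute with filtered colimits. So it suffices to show that $F(Q)\to F^\sharp(Q)$ is an equivalence for $Q=\Ut^{m+1}$.

Evaluating on the clopen subschemes of $Q$, we obtain a map of $r$-truncated sheaves on the profinite set $\pi_0(Q)$. By Theorem \ref{thm:acyclic} each component of $Q$ is a strict localization $X_{(w)}$. The stalk of our map at this component is the map of étale stalks $F_w\to F^\sharp_w$, which is an equivalence. A map of truncated sheaves on a topological space that is an equivalence on all stalks is an equivalence.
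\end{proof}

Recall that the protruncated étale shape of $X$ is the prospace that corepresents the functor sending a truncated space $K$ to the global sections of the constant sheaf with value $K$ \cite[\S\S4.2 \& 11.1]{BGH}.

\begin{cor}\label{cor:shape}
Let $X$ be a separated noetherian stack. Then the protruncated étale shape of $X$ is the protruncation of the prospace $\{|\pi_0(U_\lambda^{\bullet+1})|\}_\lambda$.
\end{cor}

\begin{proof}
For a truncated space $K$, the presheaf $V\mapsto\Map(\pi_0(V),K)$ satisfies the hypotheses of Theorem \ref{thm:nonabelian}. Its sheafification is the constant sheaf with value $K$. The theorem identifies the global sections of this sheaf with $\colim_\lambda\Map(|\pi_0(U_\lambda^{\bullet+1})|,K)$.
\end{proof}

\begin{nul}
When $X$ is a scheme, the Homotopy Theorem of \cite[\S12.5]{BGH} shows that these Čech nerves also compute the protruncated classifying prospace of the profinite category $\Gal(X)$.
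\end{nul}

\section{Detecting separatedness}\label{sec:separation}

We finish with the converse. In \S\ref{subsec:lifting} we record two lemmas, and in \S\ref{subsec:separation} we prove the Separation Theorem. In \S\ref{subsec:example} we give an explicit example with affine diagonal.

\subsection{Lifting cocycles \& extracting roots}\label{subsec:lifting}

\begin{lem}\label{lem:lift}
Let $X$ be an algebraic space with the étale topology, or a noetherian scheme with the Nisnevich topology. Let $0\to F\to E\to N\to0$ be an exact sequence of abelian sheaves, and assume that $\cH^2(X,F)\to\HH^2(X,F)$ is surjective. Then for every covering $U\to X$ and every Čech cocycle $c\in N(U\times_XU)$, there is a covering $U'\to X$ with an $X$-morphism $U'\to U$ such that the pullback of $c$ lifts to $E(U'\times_XU')$.
\end{lem}

\begin{proof}
Embed $F$ in an injective sheaf $J$. Let $Q=J/F$, and let $Q_0\subset Q$ be the image of $J$ as a presheaf. The connecting maps give compatible isomorphisms
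\[
\cH^1(X,Q_0)\cong\cH^2(X,F)\qquad\text{and}\qquad\cH^1(X,Q)\cong\HH^1(X,Q)\cong\HH^2(X,F).
\]
Our assumption thus says that $\cH^1(X,Q_0)\to\cH^1(X,Q)$ is surjective.

Extend $F\to J$ to $E$. This induces a map $\varphi\colon N\to Q$, and $E\cong J\times_QN$. After refining $U$, we can write $\varphi(c)=c_0+dq$ with $c_0\in Q_0(U\times_XU)$ and $q\in Q(U)$. After refining again, $q$ lies in $Q_0(U)$. Then $\varphi(c)$ lifts to $J$, and so $c$ lifts to $E$.
\end{proof}

\begin{lem}\label{lem:roots}
Let $S$ be a ring, $f\in S$, and $n\geq3$. The open subscheme of
\[
\Spec S[Y]/(Y^n-Y-f)
\]
on which $nY^{n-1}-1$ is invertible is affine, and is étale and surjective over $\Spec S$.
\end{lem}

\begin{proof}
Only surjectivity needs proof. We may assume that $S$ is an algebraically closed field, and we must find a simple root. Suppose that every root is multiple. Each root $\theta$ then satisfies $n\theta^{n-1}=1$, so $n\theta\neq0$ and $(1-n)\theta=nf$. If $n=1$ in $S$, then $f=0$ and $0$ is a root, a contradiction. Otherwise there is only one root, and the polynomial is $(Y-\theta)^n$. Its coefficient of $Y^{n-1}$ is then $-n\theta\neq0$, again a contradiction.
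\end{proof}

\begin{nul}\label{nul:valuation}
If $\nu$ is a valuation on a field, $\nu(f)<0$, and $\theta^n-\theta=f$, then $\nu(\theta)=\nu(f)/n$.
\end{nul}

\subsection{The proof of the Separation Theorem}\label{subsec:separation}

\begin{thm}[Separation]\label{thm:separation}
The following are equivalent for a quasiseparated algebraic space $X$ of finite type over a noetherian ring $k$.
\begin{enumerate}
\item[\upshape(1)] $X$ is separated.
\item[\upshape(2)] $\Gal(X)$ has multicoproducts.
\item[\upshape(3)] The map $\cH^n(X,F)\to\HH^n(X,F)$ is bijective for every abelian étale sheaf $F$ and every $n$.
\item[\upshape(4)] The map $\cH^2(X,F)\to\HH^2(X,F)$ is surjective for every constructible sheaf $F$ of $\FF_2$-vector spaces.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems \ref{thm:multi} and \ref{thm:cech}, (1) implies (2) and (3), and clearly (3) implies (4). We assume that $X$ is not separated and show that (2) and (4) both fail.

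Let $U\to X$ be an étale surjection with $U$ affine, and put $\Gamma=U\times_XU$. The monomorphism of noetherian schemes $\Gamma\to U\times_kU$ is of finite type and is not proper. By the valuative criterion \cite[II, 7.3.8]{EGA}, there are a discrete valuation ring $O$ with fraction field $K$ and distinct morphisms $f_1,f_2\colon\Spec O\to X$ with the same restriction $\xi\colon\Spec K\to X$. They remain distinct after any faithfully flat extension of $O$, so we may assume that $O$ is strictly henselian. Let $\overline K$ be a separable closure of $K$, with Galois group $I$ and valuation ring $\overline O$. Let $\nu$ be its valuation, normalized by $\nu(K^\times)=\ZZ$.

\medskip\noindent\emph{Condition {\upshape(2)} fails.}
The morphisms $f_1$ and $f_2$ factor through strict localizations $X_{(x)}$ and $X_{(y)}$. They define a $K$-point $p$ of $P=X_{(x)}\times_XX_{(y)}$. Suppose that the component of $\Gal(P)\simeq\Cocone(x,y)$ containing the geometric point over $p$ has an initial object $w$. Then the $\overline K$-point of $P$ induced by $p$ has exactly one lift to $P_{(w)}$. This lift is $I$-invariant, so it is given by a homomorphism $\OO(P_{(w)})\to K$.

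Let $f\in K$ be in the image of this homomorphism. As $P_{(w)}$ is strictly local, Lemma \ref{lem:roots} shows that $Y^n-Y-f$ has a root in $K$ for every $n\geq3$. By \ref{nul:valuation}, this forces $f\in O$. Hence $p$ extends to an $O$-point of $P$. Its projections to the affine schemes $X_{(x)}$ and $X_{(y)}$ agree with the lifts of $f_1$ and $f_2$ over $K$, and therefore over $O$. So $f_1=f_2$, a contradiction.

\medskip\noindent\emph{Condition {\upshape(4)} fails.}
For an étale $X$-scheme $W$ of finite type, write $W_\xi$ for the finite $I$-set of $\overline K$-points of $W$ over $\xi$. Call such a point \emph{integral} if it extends to an $\overline O$-point of $W$. We first construct an étale surjection $W\to\Gamma$ with the following property.
\begin{itemize}
\item[($\dagger$)] Every point of $W_\xi$ whose image in $\Gamma_\xi$ is not integral has an $I$-orbit of even cardinality.
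\end{itemize}
Cover $\Gamma$ by finitely many affine opens $\Gamma_a$. For each $a$ and each nonintegral $\gamma\in\Gamma_\xi$ that lies in $\Gamma_a$, choose $f\in\OO(\Gamma_a)$ with $\nu(f(\gamma))<0$. Choose a power $n\geq4$ of $2$ such that $\nu(f(\gamma))/n$ has even denominator, and form the covering of $\Gamma_a$ given by Lemma \ref{lem:roots}. Let $W_a$ be the fiber product over $\Gamma_a$ of these finitely many coverings, and let $W=\coprod_aW_a$. By \ref{nul:valuation}, the field of definition of a point of $W_\xi$ over a nonintegral $\gamma$ contains an element whose valuation has even denominator. Taking the norm of this element shows that the field has even degree over $K$. This proves ($\dagger$).

Write $\FF_2[U]$ and $\FF_2[W]$ for the free sheaves of $\FF_2$-vector spaces on $U$ and $W$, and let $N$ be the kernel of the augmentation $\FF_2[U]\to\FF_2$. The map
\[
\partial=\pr_2-\pr_1\colon\FF_2[W]\to N
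\]
is surjective on stalks. Its kernel $F$ is constructible. Suppose that $\cH^2(X,F)\to\HH^2(X,F)$ is surjective. By Lemma \ref{lem:lift}, the tautological cocycle $[\pr_2]-[\pr_1]\in N(\Gamma)$ lifts to a section of $\FF_2[W]$ over $U'\times_XU'$, for some covering $U'$ that refines $U$.

Lift $f_1$ and $f_2$ to $O$-points of $U'$. Let $u_1,u_2\in U_\xi$ be the images of their generic points. Evaluating our section at the resulting $K$-point of $U'\times_XU'$, we obtain an $I$-invariant element
\[
b\in\FF_2[W_\xi]\qquad\text{with}\qquad\partial b=[u_2]-[u_1].
\]

Define $\chi\colon U_\xi\to\FF_2$ by setting $\chi(u)=1$ if $u$ extends to an $\overline O$-point of $U$ lying over $f_1$, and $\chi(u)=0$ otherwise. Extend $\chi$ linearly. It is $I$-invariant. Since $U$ is affine, extensions of points of $U$ are unique. Hence $\chi(u_1)=1$ and $\chi(u_2)=0$, so that $\chi(\partial b)=1$. For the same reason, $\chi(u)=\chi(u')$ whenever $(u,u')\in\Gamma_\xi$ is integral.

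By ($\dagger$), the $I$-invariant function $\chi\circ\partial$ on $W_\xi$ is therefore supported on orbits of even cardinality. The coefficients of $b$ are constant on orbits, so $\chi(\partial b)=0$. This is a contradiction.
\end{proof}

\begin{nul}
In particular, the separatedness of such an algebraic space depends only on the category $\Gal(X)$, without its topology.
\end{nul}

\begin{wrn}\label{wrn:finiteness}
Some finiteness hypothesis is necessary. Take a valuation ring of rank one with algebraically closed fraction field, and glue two copies of its spectrum along the generic point. The resulting scheme $X$ is not separated. However, all fiber products of the two copies over $X$ are strictly local, so $X$ satisfies (2) and (3).
\end{wrn}

\subsection{Example: The plane with a doubled line}\label{subsec:example}

The following is a variant of Grothendieck's example for the Zariski topology \cite[\S3.8]{Tohoku}.

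\begin{exm}\label{exm:plane}
Over an algebraically closed field, glue two copies $U_1$ and $U_2$ of the plane with coordinates $s,t$ along the open set $s\neq0$. The resulting smooth scheme $X$ has affine diagonal. Let $i\colon Z\to X$ be the closed subscheme defined by $t(t-s)=0$, and let $F$ be the kernel of the surjection $\ZZ\to i_*\ZZ$. We claim that $\cH^2(X,F)\to\HH^2(X,F)$ is not surjective, in either the étale or the Nisnevich topology.

The scheme $Z\cap U_1\cap U_2$ consists of two disjoint punctured lines. Let $c$ be the function that is $0$ on $t=0$ and $1$ on $t=s$. It defines a Čech cocycle of $i_*\ZZ$ for the covering $U=U_1\sqcup U_2$. If the claim were false, then Lemma \ref{lem:lift} would extend $c$ to a locally constant function on $U'\times_XU'$, for some refinement $U'$ of $U$.

Let $S$ be the henselization of the plane at the origin. Both morphisms $S\to U_j\subset X$ lift to $U'$, and together they give a morphism $S_s\to U'\times_XU'$ lying over $U_1\times_XU_2$. The scheme $S_s$ is connected and meets both punctured lines. So no locally constant function on $S_s$ restricts to $c$, and the claim follows.
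\end{exm}

\end{document}
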